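\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{problem}{Extremal Problem}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title[On the simultaneous approximation constant]{On the simultaneous approximation constant in high dimensions\\ via nested cube packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C_n$ be the best constant in Dirichlet's theorem on the simultaneous approximation of $n$ real numbers. We prove that $C_n\ge \exp\big(-O(n^{2/3}(\log n)^{8/3})\big)$. In particular $C_n^{1/n}\to1$, while the lower bounds obtained from number fields are exponentially small. The proof reduces the question to an extremal problem about nested lattice packings of cubes, and constructs such packings from congruences along the edges of a weighted graph.
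\end{abstract}

\maketitle

\section{Introduction}

\subsection{The simultaneous approximation constant}
For $x\in\R^n$, let $\|x\|$ be the distance from $x$ to $\Z^n$ in the maximum norm. By Dirichlet's theorem, for each $\alpha\in\R^n$ there are infinitely many integers $q\ge1$ with $\|q\alpha\|<q^{-1/n}$. The extent to which this can be improved is measured by
\[
C_n:=\sup_{\alpha\in\R^n}\ \liminf_{q\to\infty}\ q\,\|q\alpha\|^n .
\]
Hurwitz's theorem says that $C_1=1/\sqrt5$, and no other value is known. For instance, Cassels \cite{Ca} and Nowak \cite{No} showed that $2/7\le C_2\le 64/169$. For general $n$, Minkowski proved that $C_n\le (n/(n+1))^n$. This was sharpened by Blichfeldt \cite{Bl} and Spohn \cite{Sp}, whose bounds also tend to positive limits as $n\to\infty$. Accounts of the problem are given in \cite{Ba,Sz}.

\subsection{Bounds via number fields}
To bound $C_n$ from below one must produce badly approximable vectors. The classical source of these is algebraic number theory.

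\begin{theoremA}[Furtw\"angler \cite{Fu}]
If $D$ is the discriminant of a real number field of degree $n+1$, then $C_n\ge |D|^{-1/2}$.
\end{theoremA}

Using work of Davenport \cite{Da2}, Cassels \cite{Ca} inserted a volume factor in this inequality. It was studied further by Cusick \cite{Cu}, by Krass \cite{Kr}, who obtained the factor $(16/9)^{\lfloor n/4\rfloor}$, and by Basalov \cite{Ba}. By Minkowski's discriminant bound, the resulting estimates decay at least exponentially in $n$. Thus the classical upper and lower bounds do not determine even the exponential order of $C_n$.

\subsection{Bounds via nested cube packings}
Our main result determines this order, with a power saving.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all $n\ge2$,
\[
C_n\ge \exp\big(-c\,n^{2/3}(\log n)^{8/3}\big).
\]
Consequently, $C_n^{1/n}=1-O\big(n^{-1/3}(\log n)^{8/3}\big)$.
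\end{theorem}

In other words, if $\theta<1$ and $n$ is large, Dirichlet's inequality cannot be replaced by $\|q\alpha\|<\theta q^{-1/n}$.

The proof does not use number fields. Call a lattice in $\R^k$ \emph{triangular} if, for some ordering of the coordinates, it has a triangular basis matrix with positive diagonal entries. We call these entries the \emph{pivots}. Such a lattice tiles space by a box whose sides are the pivots, and by Haj\'os's theorem \cite{Ha} every lattice tiling by cubes is of this form. The same lattice may be triangular for many orderings, with different pivots for each.

Let $r>1$ and $\Gamma\ge1$. An \emph{$(r,\Gamma)$-chain} in $\R^k$ is a sequence of lattices $\Lambda_0\subset\Lambda_1\subset\cdots$ such that, for every $t\ge 0$,
\begin{itemize}
\item the group $\Lambda_{t+1}/\Lambda_t$ is cyclic;
\item $\Lambda_t$ is triangular, for an ordering that may depend on $t$, with all pivots in $[r^{-t},\Gamma r^{-t}]$.
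\end{itemize}
Its \emph{defect} is $\Delta:=\sup_t r^{tk}\det\Lambda_t$. Thus $\Lambda_t$ packs cubes of side $r^{-t}$ with density at least $1/\Delta$.

\begin{problem}[EP1]
Given $k$, minimize $r^k\Delta$ over the $(r,\Gamma)$-chains in $\R^k$.
\end{problem}

The chain $\Lambda_t=2^{-t}\Z$ is perfect for $k=1$, but has $r=2$. In high dimensions we can take $r$ close to $1$ and still keep the defect small.

\begin{theorem}\label{thm:chain}
For every sufficiently large $k$, there is an $(r,\Gamma)$-chain in $\R^k$ with
\[
\log r\asymp k^{-1/3}(\log k)^{5/3},\qquad \log\Gamma\ll(\log k)^2,\qquad \log\Delta\ll k^{2/3}(\log k)^{8/3}.
\]
\end{theorem}

In Section \ref{sec:transfer}, we show that a chain gives a badly approximable vector in slightly higher dimension, and deduce Theorem \ref{thm:main} from Theorem \ref{thm:chain}. In Section \ref{sec:chain}, we prove Theorem \ref{thm:chain}.

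Some ingredients have well-known precedents. We obtain $\alpha$ as a limit of rational points whose associated lattices are under control, as in Cheung and Chevallier \cite{CC}. We do so through a sequence of almost orthogonal integer bases, as in Roy \cite{Ro}. Errors are removed by cyclic projections, which is Kaczmarz's method \cite{Ka}. The grid in Section \ref{sec:chain} is Elekes's configuration of points and lines \cite{El}. Nearly perfect lattice packings of cubes are used for a different purpose in \cite{BPZ}, and the orderings that make a given cube tiling triangular are described in \cite{Fr}.

\begin{remark}
Davenport \cite{Da1,Da2} proved that $C_n$ is also the best constant for a single linear form in $n$ variables, and that $1/C_n$ is the critical determinant of the star body $|x_0|\max_{1\le i\le n}|x_i|^n\le1$. Theorem \ref{thm:main} therefore applies to both of these quantities.
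\end{remark}

\subsection{Notation}
We write $|\cdot|$ for the Euclidean norm of a vector and the operator norm of a matrix, and $|\cdot|_\infty$ for the maximum norm. The dual of a lattice $\Lambda$ is $\Lambda^*$, and $\{x\}=x-\lfloor x\rfloor$. All implied constants are absolute. The auxiliary notation of Sections \ref{sec:transfer} and \ref{sec:chain} is local to each section.

\section{Chains of lattices and badly approximable vectors}\label{sec:transfer}

The following lemma relates (EP1) to $C_n$.

\begin{lemma}\label{lem:transfer}
Let $n=k+h$ be sufficiently large, where $k\ge 1$ and $h\ge4$ is even. Suppose that there is an $(r,\Gamma)$-chain in $\R^k$ with defect $\Delta$, and that
\[
A:=r^{h/12}\ge n^3\Gamma .
\]
Then $C_n\ge\Delta^{-1}r^{-n-3h^2}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n$ be large, $h=2\lfloor\sqrt n/2\rfloor$ and $k=n-h$. Take the chain of Theorem \ref{thm:chain}. Then $\log A\gg n^{1/6}$, so Lemma \ref{lem:transfer} gives $C_n\ge\Delta^{-1}r^{-4n}$, which is the required bound. For the finitely many remaining $n$, we have $C_n>0$ by Theorem A. The last assertion follows since $C_n\le1$.
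\end{proof}

The rest of this section proves Lemma \ref{lem:transfer}. Triangularity is used only through three consequences:
\begin{equation}\label{eq:geometry}
\min_{0\ne x\in\Lambda_t}|x|_\infty\ge r^{-t},\qquad
\min_{x\in\Lambda_t}|x-u|\le n\Gamma r^{-t},\qquad
\min_{\xi\in\Lambda_t^*}|\xi-u|\le nr^{t}
\end{equation}
for all $u\in\R^k$. The first holds because the first non-zero coordinate of a lattice vector is a multiple of the corresponding pivot. The others follow by rounding one coordinate at a time, since $\Lambda_t^*$ is triangular with the reciprocal pivots.

We also need a result of Davenport.

\begin{lemma}[{\cite[Chapter I, Theorem II]{CaBook}}]\label{lem:dav}
Let $c_1,\dots,c_n\in\R^{n+1}$. As $S\to\infty$, there are bases $a_1,\dots,a_{n+1}$ of $\Z^{n+1}$ such that $a_i=Sc_i+o(S)$ for $1\le i\le n$.
\end{lemma}

\subsection{A sequence of bases}
For a large number $S$ and $v=(a,a_0)\in\Z^n\times\Z$, put
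\[
\psi(v)=(\psi'(v),\psi''(v)):=S^{-1}(a_1,\dots,a_k,\,A^{12}a_{k+1},\dots,A^{12}a_n)\in\R^k\times\R^h .
\]
Let $\ell_i:=A^{-9}r^i$. If $i\equiv j \pmod n$ with $1\le j\le k$, let $f_i$ be the $j$-th coordinate vector of $\R^k$. Otherwise, let $f_i=0$.

We construct vectors $b_0,b_1,\ldots\in\Z^{n+1}$ and homomorphisms $\Phi_t:\Lambda_t^*\to\Z^{n+1}$ with the following properties, where $y_i:=\psi''(b_i)$ and $\omega_i:=y_i/|y_i|$.
\begin{enumerate}
\item[(a)] $\big||y_i|-\ell_i\big|\le\ell_i/A$ and $|\psi'(b_i)-A\ell_if_i|\le\ell_i/A$.
\item[(b)] If $0<j-i<h$, then $|\langle\omega_i,\omega_j\rangle|\le2/A$. If $h/2\le j-i<h$, then $|\langle\omega_i,\omega_j\rangle|\le1/A$.
\item[(c)] The map $(\xi,c_0,\dots,c_h)\mapsto\Phi_t(\xi)+\sum_{i=0}^hc_ib_{t+i}$ is an isomorphism $\Lambda_t^*\oplus\Z^{h+1}\to\Z^{n+1}$.
\item[(d)] $\psi(\Phi_t(\xi))=(\xi,0)+E_t\xi$, where $E_t:\R^k\to\R^n$ is linear and $|E_t|\le A^{-4}$.
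\end{enumerate}

By Lemma \ref{lem:dav}, read by columns, for large $S$ there is a basis of $\Z^{n+1}$ whose image under $\psi$ is as close as we wish to any $n+1$ given vectors. We take the vectors $(\xi,0)$, with $\xi$ in a basis of $\Lambda_0^*$, and $(A\ell_if_i,\ell_ie_i)$ for $0\le i\le h$. Here the $e_i$ are the coordinate vectors of $\R^h$, indexed modulo $h$. This gives $\Phi_0$ and $b_0,\dots,b_h$ satisfying (a)--(d), with $|E_0|\le A^{-6}$. From now on $S$ is fixed.

Suppose that $\Phi_0,\dots,\Phi_t$ and $b_0,\dots,b_{t+h}$ have been constructed. Write $z_i:=\psi(b_i)$, so that $\ell_i/2\le|z_i|\le2A\ell_i$.

\subsubsection{The next homomorphism}
By \eqref{eq:geometry}, there is $w\in\Lambda_{t+1}$ that generates $\Lambda_{t+1}/\Lambda_t$ and lies within $n\Gamma r^{-t}$ of $E_t^Tz_t/|z_t|^2$. In particular,
\begin{equation}\label{eq:w}
|w|\ll A^5r^{-t}.
\end{equation}
For $\xi\in\Lambda_{t+1}^*$, define $\Phi_{t+1}(\xi):=\Phi_t(\xi)-\langle\xi,w\rangle b_t$. If $\Pi_i$ denotes the orthogonal projection onto $z_i^\perp$, then
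\begin{equation}\label{eq:E}
E_{t+1}=E_t-z_tw^T,\qquad |E_{t+1}-\Pi_tE_t|\le 2n\Gamma A^{-8}\le A^{-7}.
\end{equation}

Consider a block of indices $sn<i\le(s+1)n$, all at most $t$. By (a), the unit vector $z_i/|z_i|$ equals $(f_i,0)+O(1/A)$ for the first $k$ indices of the block, and $(0,\omega_i)+O(1/A)$ for the last $h$. By (b), these $n$ unit vectors have pairwise inner products $O(1/A)$.

Apply the projections of the block in turn to a unit vector. Its component along $z_i$ vanishes after $\Pi_i$, and changes by $O(1/A)$ at each later step. The product of these projections therefore has norm $O(n^{3/2}/A)\le1/2$. Iterating \eqref{eq:E}, we get $|E_{t+1}|\le A^{-6}+O(nA^{-7})\le A^{-4}$. This is (d).

\subsubsection{The next vector}
Let $M=[\Lambda_{t+1}:\Lambda_t]$ and $j=t+h+1$. The homomorphism
\[
\Lambda_t^*\oplus\Z\to\Z,\qquad(\xi,c)\mapsto M(\langle\xi,w\rangle+c)
\]
is onto, and its kernel is $\{(\xi,-\langle\xi,w\rangle):\xi\in\Lambda_{t+1}^*\}$. Let $\Xi$ be the set of $\xi\in\Lambda_t^*$ for which $c:=1/M-\langle\xi,w\rangle$ is an integer. It is a coset of $\Lambda_{t+1}^*$. It follows that (c) holds at time $t+1$ if we put
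\[
b_j:=\Phi_t(\xi)+c\,b_t+b,
\]
for any $\xi\in\Xi$ and any integer combination $b$ of $b_{t+1},\dots,b_{t+h}$. By \eqref{eq:E},
\begin{equation}\label{eq:new}
\psi(b_j)=(\xi,0)+E_{t+1}\xi+z_t/M+\psi(b).
\end{equation}

We first choose $b$. Let $I=\{t+2,\dots,t+1+h/2\}$, and let $\nu=\omega_{t+1}-\sum_{i\in I}\theta_i\omega_i$ be orthogonal to every $\omega_i$ with $i\in I$. By (b), we have $\sum|\theta_i|\ll h/A$, and hence
\begin{equation}\label{eq:nu}
|\nu|=1+O(h/A^2),\qquad|\langle\nu,\omega_i\rangle|\le1/A+O(h/A^2)\quad\text{for } t+1+h/2<i\le t+h.
\end{equation}
Write $\ell_j\nu$ as a real combination of the $y_i$ with $i\in I\cup\{t+1\}$. Round the coefficients to integers, and let $b$ be the same combination of the $b_i$. For these indices $\ell_i\le r^{-h/2}\ell_j=A^{-6}\ell_j$, so
\[
\psi''(b)=\ell_j\nu+O(hA^{-6}\ell_j),\qquad|\psi'(b)|\ll A\ell_j .
\]

Next, note that $\ell_j=A^3r^{t+1}$. By \eqref{eq:geometry}, we may choose $\xi\in\Xi$ within $\ell_j/A^2$ of $A\ell_jf_j-\psi'(b)$. Then $|\xi|\ll A\ell_j$, and \eqref{eq:new} gives
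\[
\psi'(b_j)=A\ell_jf_j+O(\ell_j/A^2),\qquad y_j=\ell_j\nu+O(\ell_j/A^2).
\]
The indices $i$ with $h/2\le j-i<h$ are exactly those in $I$. Thus \eqref{eq:nu} shows that (a) and (b) hold for $b_j$, and the induction is complete.

\subsection{The limit vector}
Let $P_t$ be the subgroup generated by $\Phi_t(\Lambda_t^*)$ and $b_{t+1},\dots,b_{t+h}$. In the decomposition (c) of $v=(a,a_0)$, the coefficient of $b_t$ has the form $\pm(a\cdot p_t+a_0Q_t)$. Here $(p_t,Q_t)\in\Z^{n+1}$ is primitive, $Q_t\ge0$, and the sign depends only on $t$. By Cramer's rule,
\[
Q_t=S^nA^{-12h}(\det\Lambda_t)^{-1}\,|\det T_t|\prod_{i=1}^h|y_{t+i}|,\qquad
T_t:=\begin{pmatrix}\mathrm{Id}+E_t'&U_t\\E_t''&\Omega_t\end{pmatrix},
\]
where $E_t'$ and $E_t''$ are the two blocks of $E_t$, and the last $h$ columns of $T_t$ are the vectors $z_{t+i}/|y_{t+i}|$.

We have $|U_t|\ll A\sqrt h$ and $|\Omega_t^T\Omega_t-\mathrm{Id}|\ll h/A$. By (d), the Schur complement $\Omega_t-E_t''(\mathrm{Id}+E_t')^{-1}U_t$ differs from $\Omega_t$ by $O(A^{-2})$. Therefore $|\det T_t|=1+O(n^2/A)$ and $|T_t^{-1}|\ll A^2$. It follows that
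\begin{equation}\label{eq:Q}
Q_t\ge\Delta^{-1}S^nr^{tn-2h^2},\qquad Q_{t+1}\ge2Q_t .
\end{equation}
Put $\alpha_t:=p_t/Q_t$. To $x=(x',x'')\in\R^k\times\R^h$ we associate $X=(X',X''):=S(x',A^{-12}x'')$, so that $a\cdot x=\langle\psi(v),X\rangle$.

We claim that
\begin{equation}\label{eq:sep}
\|q\alpha_t\|\ge(1-1/n)\,S^{-1}r^{-t}\qquad\text{for }0<q<Q_t.
\end{equation}
Suppose that $x=q\alpha_t-p$, with $p\in\Z^n$, has smaller maximum norm. Since $(p_t,Q_t)$ is primitive, $x\ne0$. For every $v\in P_t$, the number $\langle\psi(v),X\rangle=-qa_0-a\cdot p$ is an integer.

Taking $v=\Phi_t(\xi)$, we find that $X'+E_t^TX\in\Lambda_t$. This vector has maximum norm less than $(1-1/n+\sqrt nA^{-4})r^{-t}<r^{-t}$, so it is zero. Hence $|X'|\le A^{-4}|X|$, and
\[
|X|\le2|X''|\le2\sqrt n\,A^{-12}r^{-t}.
\]
For $1\le i\le h$ we have $|z_{t+i}|\le2A^4r^t$, so the integers $\langle z_{t+i},X\rangle$ vanish as well. Thus $T_t^TX=0$, and $x=0$. This contradiction proves \eqref{eq:sep}.

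Now take $x=\alpha_t-\alpha_{t+1}$. For $v\in P_{t+1}$, the number $\pm Q_t\langle\psi(v),X\rangle$ is the coefficient of $b_t$ in the decomposition of $v$ at time $t$. In the notation of the inductive step, this says that
\[
\pm Q_t\,T_{t+1}^TX=(-w,\,0,\dots,0,\,c/|y_j|).
\]
Since $|c|\le1+|\xi||w|$, \eqref{eq:w} shows that the right-hand side is $O(A^6r^{-t})$. So $|x|\ll A^{20}r^{-t}/(SQ_t)$. By \eqref{eq:Q}, the points $\alpha_t$ converge to some $\alpha$, and
\[
|\alpha-\alpha_t|\le A^{21}r^{-t}/(SQ_t).
\]

Given a large $q$, choose $t$ with $A^{-22}Q_{t-1}<q\le A^{-22}Q_t$. By \eqref{eq:sep}, we have $\|q\alpha\|\ge(1-2/n)S^{-1}r^{-t}$. Then \eqref{eq:Q} gives
\[
q\|q\alpha\|^n\ge(1-2/n)^nA^{-22}\Delta^{-1}r^{-n-2h^2}\ge\Delta^{-1}r^{-n-3h^2}.
\]
This proves Lemma \ref{lem:transfer}. \qed

\section{Constructing the chain}\label{sec:chain}

We first describe the plan. The coordinates are the vertices of a graph, and each edge imposes a congruence between its endpoints modulo its own prime. For a given ordering, that prime appears in the pivot of the later endpoint. Reversing the order along a path multiplies each interior pivot by a ratio of two large primes, which can be very close to $1$.

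The difficulty is at the ends of the paths, where the pivots change by large factors that could accumulate over time. To prevent this, we let the total weight of the edges decrease towards the boundary of the graph. Since each prime must remain large, vertices near the boundary have fewer edges and are updated less often.

\subsection{The graph}
Let $C_0$ be a large absolute constant. Let $m$ be the largest power of $2$ with $C_0^2m^3(\log m)^2\le k$, and put
\[
K=\lfloor\sqrt{k/m}\rfloor,\qquad\rho=8\log m,\qquad\eps=\rho/m,\qquad r=e^{\eps},\qquad W=(\log m)^2 .
\]
Thus $m\asymp k^{1/3}(\log k)^{-2/3}$ and $C_0m\log m-1\le K\ll m\log m$. The \emph{depth} of $v=(x,y)\in\Z^2$ is
\[
d(v):=\min\{x,\ K-x,\ y/m,\ K-y/m\}.
\]
The \emph{side} of $v$ is the first of these four functions that attains the minimum. The vertices of our graph are the points of positive depth, together with $O(mK)$ isolated vertices that bring the total to $k$.

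A grid point $v$ is \emph{active} if $d(v)>K/m$. All other points, and the added isolated vertices, are inactive. The \emph{period} of an active vertex is the power of two $p=p(v)$ with
\[
K/2<p\,d(v)\le K .
\]
Then $L:=m/p$ is an even integer. We join an active $v=(x,y)$ by edges $(v,s)$ to the vertices
\[
(x+1,\ y+sp),\qquad1\le s\le L-1,
\]
and call $v$ the tail and the other endpoint the head. Each vertex is the tail of fewer than $m$ edges and the head of fewer than $m$ edges.

A \emph{cell} is the set of active vertices with a given side and period. It is the set of integer points of a convex region, on which $d$ is affine. Note that active vertices whose depths differ by at most $2$ have periods within a factor $2$ of each other.

\subsection{Weights and orderings}
Fix a cell, with period $p$. Define an $L$-periodic function $\sigma$ on $\Z$ by
\[
\sigma(\tau)=\begin{cases}2\tau,&0\le\tau<L/2,\\2(L-\tau)-1,&L/2\le\tau<L.\end{cases}
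\]
It induces a bijection from $\Z/L\Z$ to $\{0,\dots,L-1\}$, and $|\sigma(\tau+1)-\sigma(\tau)|\le2$. For an integer time $t\ge0$, put $J_p(t):=p\,\sigma(\lfloor t/p\rfloor)$ and $J(t):=2\operatorname{dist}(t,m\Z)$. Then
\begin{equation}\label{eq:J}
|J_p(t)-J(t)|\le2p .
\end{equation}

On the cell, write $d(x,y)=g_1x+g_2y/m+\text{const}$, where $|g_1|+|g_2|=1$. Let
\[
\beta(\tau):=\frac\tau L+\frac1{2L}\sum_{s=1}^{\sigma(\tau)}\Big(g_1+\frac{g_2s}L\Big).
\]
The summands have absolute value at most $1$, so $\beta$ is non-decreasing. Also $\beta(0)=0$, $\beta(\tau+L)=\beta(\tau)+1$, and $|\beta(\tau)-\tau/L|\le1/2$.

With $\varphi=(1+\sqrt5)/2$, define $G(x,s)$ for $0\le x\le K$ and $0\le s<L$ by
\[
G(x,\sigma(\tau)):=\rho\sum_{i=1}^x\big(\lfloor\beta(\tau)+\{i\varphi\}\rfloor-\beta(\tau)\big).
\]
The right-hand side is $L$-periodic in $\tau$, so $G$ is well defined, and $G(x,0)=0$. For any interval $I\subset[0,1)$, the number of $i\le x$ with $\{i\varphi\}\in I$ is $x|I|+O(\log(x+2))$; see \cite[Chapter 2, Theorem 3.4]{KN}. Hence $G(x,s)\ll\rho\log m$, with a constant independent of $C_0$ once $k$ is large.

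For $v=(x,y)$ in the cell, we give the edge $(v,s)$ the weight
\begin{equation}\label{eq:weight}
w(v,s):=\tfrac12\eps p\,d(v)+G(x,s)-G(x,s-1).
\end{equation}
The first term lies between $\rho K/4m$ and $\rho K/2m$. We now fix $C_0$ so large that
\begin{equation}\label{eq:wsize}
\rho\le w(v,s)\ll W .
\end{equation}
We also put
\[
a_t(v):=\big\lfloor\beta(\lfloor t/p\rfloor)+\{x\varphi\}\big\rfloor,
\]
and $a_t(v):=\lfloor t/m\rfloor$ for inactive $v$. In both cases, $a_t(v)$ is a non-negative integer, is non-decreasing in $t$, and satisfies
\begin{equation}\label{eq:a}
\rho\,a_t(v)=\eps t+O(\rho).
\end{equation}

We next order the vertices at time $t$. Let
\[
\Theta(x,y):=\max\{y'+J_{p(x,y')}(t):\ y'\le y,\ (x,y')\text{ active}\},
\]
with $\max\emptyset=-\infty$. There is a total order in which each column is ordered by increasing $y$, and $(x+1,z)$ precedes $(x,y)$ exactly when $z\le\Theta(x,y)$. Indeed, $\Theta$ is non-decreasing in $y$, so the columns can be inserted one at a time, each interlaced with the previous one. The added isolated vertices are placed last.

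An edge is \emph{reversed} at time $t$ if its head precedes its tail. For active $v=(x,y)$, the edge $(v,s)$ is reversed exactly when $sp\le\Theta(v)-y$. Only the points with $y'\ge y-m$ affect $\Theta(v)$, and their periods are at most $2p$. So \eqref{eq:J} gives
\begin{equation}\label{eq:Theta}
|\Theta(v)-y-J(t)|\le4p .
\end{equation}
If all these points lie in the cell of $v$, then $\Theta(v)-y=J_p(t)$.

Let $F_t(v)$ be the total weight of the reversed edges with tail $v$, minus the total weight of the reversed edges with head $v$. Call an active $v=(x,y)$ \emph{regular} if all points $(x',y')$ with $x'\in\{x-1,x\}$ and $y-2m\le y'\le y$ lie in its cell. All other vertices are \emph{irregular}.

\begin{lemma}\label{lem:flow}
Let $t\ge0$, and put $H_t(v):=F_t(v)-\rho\,a_t(v)+\eps t$.
\begin{enumerate}
\item[(i)] If $v$ is regular, then $0\le H_t(v)\le\eps p(v)$.
\item[(ii)] For every vertex $v$, we have $H_t(v)\ll W$.
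\item[(iii)] There are $O(m^2W)$ irregular vertices, and $\sum_{v\text{ active}}\eps p(v)\ll m^2W^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\tau=\lfloor t/p\rfloor$. The reversed edges at $v$ are $(v,s)$ and $(u_s,s)$ for $1\le s\le\sigma(\tau)$, where $u_s=(x-1,y-sp)$. We have $d(v)-d(u_s)=g_1+g_2s/L$ and $\eps p=\rho/L$. Summing \eqref{eq:weight} over $s$, we find
\[
F_t(v)=\rho\Big(\beta(\tau)-\frac\tau L\Big)+G(x,\sigma(\tau))-G(x-1,\sigma(\tau))=\rho\,a_t(v)-\eps p\tau .
\]
Thus $H_t(v)=\eps(t-p\tau)$.

\smallskip
(ii) By \eqref{eq:a}, it is enough to prove that $F_t(v)\ll W$ for a grid vertex $v=(x,y)$. We show that each of the two totals in $F_t(v)$ equals
\begin{equation}\label{eq:total}
\tfrac12\eps\,d(v)J(t)+O(W).
\end{equation}

Consider first the edges with tail $v$. If $v$ is inactive there are none, and $\eps d(v)J(t)\le\eps K\ll W$. If $v$ is active, then by \eqref{eq:Theta} the reversed ones are those with $s$ up to $J(t)/p+O(1)$. The terms $G$ in \eqref{eq:weight} telescope, and $\eps p\,d(v)\ll W$. This gives \eqref{eq:total}.

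The edges with head $v$ have tails among the points $v_j=(x-1,y-j)$, $1\le j<m$. Their depths are $d(v)+O(1)$, so they meet $O(1)$ cells, each in an interval of values of $j$. Let $I$ be one such interval, and $p$ the period of its cell. For $j\in I$, there is an edge from $v_j$ to $v$ exactly when $p\mid j$.

By \eqref{eq:Theta}, with $O(1)$ exceptions, this edge is reversed exactly when $j\le J(t)$. The exceptions contribute $O(W)$, by \eqref{eq:wsize}. The tails lie in one column and one cell, so the terms $G$ telescope again. The contribution of $I$ is therefore
\[
\tfrac12\eps\,d(v)\cdot\#\{j\in I:j\le J(t)\}+O(W+\eps m).
\]
If some $v_j$ is inactive, then $d(v)\le K/m+1$ and $\eps d(v)m\ll W$. Such $j$ may thus be included in the count at a cost of $O(W)$. Adding over the intervals, we get \eqref{eq:total}.

\smallskip
(iii) For $D\ge1$, there are $O(DmK)$ grid vertices of depth at most $D$. Hence there are $O(K^2)$ inactive vertices. In the coordinates $(x,y/m)$, the boundaries of the cells lie on $O(\log m)$ segments of length $O(K)$. An irregular active vertex is within distance $O(1)$ of one of them, so there are $O(mK\log m)$ such vertices. Both counts are $O(m^2W)$.

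Finally, $O(mK^2/p)$ vertices have period $p$, and there are $O(\log m)$ periods. So $\sum\eps p(v)\ll\rho K^2\log m\ll m^2W^2$.
\end{proof}

\subsection{The lattices}
We now prove Theorem \ref{thm:chain}. Let $\delta=m^{-2}$. By Ingham's theorem \cite{In}, the interval $[X,X+Y]$ contains $\gg Y/\log X$ primes if $X$ is large and $X^{2/3}\le Y\le X$. Consequently, for every $u\ge\rho$, at least $m^5$ primes have logarithm in $[u-\delta,u]$.

The graph has fewer than $km\ll m^4W$ edges. By \eqref{eq:wsize}, we can therefore choose pairwise distinct primes $N_e$ for the edges $e$, and $R_v^\pm$ for the vertices $v$, with
\[
|\log N_e-w(e)|\le\delta,\qquad\rho-\delta\le\log R_v^-\le\rho\le\log R_v^+\le\rho+\delta .
\]
Put $D_0(v)=1$. Obtain $D_{a+1}(v)$ from $D_a(v)$ by multiplying by $R_v^-$ if $\log D_a(v)\ge a\rho$, and by $R_v^+$ otherwise. Then $|\log D_a(v)-a\rho|\le\delta$ for all $a$.

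Let $\mathcal L_t$ be the lattice of rational vectors $(u_v)$ such that
\[
D_{a_t(v)}(v)\,u_v\in\Z\ \text{ for every vertex }v,\qquad u_v\equiv u_{v'}\!\!\pmod{N_e}\ \text{ for every edge }e=vv' .
\]
The congruences make sense because the denominators are prime to $N_e$. Since $a_t(v)$ is non-decreasing, $\mathcal L_t\subset\mathcal L_{t+1}$. The quotient embeds in a product of cyclic groups, one for each vertex, with pairwise coprime orders. It is therefore cyclic.

Use the ordering at time $t$. Let $B_t(v)$ be the product of the primes $N_e$ over the edges that join $v$ to earlier vertices. If a vector of $\mathcal L_t$ vanishes at all vertices before $v$, then its coordinate at $v$ is an integer multiple of $B_t(v)/D_{a_t(v)}(v)$. Every such multiple occurs, since the later coordinates can be chosen successively by the Chinese remainder theorem. So $\mathcal L_t$ is triangular, with these numbers as its pivots.

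Let $B(v)$ be the product of the primes $N_e$ over all edges with head $v$. Let $\kappa_v=\eps$ if $v$ is regular, and $\kappa_v=C_1W$ otherwise, where $C_1$ is a large constant. Define $\Lambda_t$ by multiplying the coordinate of $\mathcal L_t$ at each $v$ by $e^{\kappa_v}/B(v)$. These factors do not depend on $t$, so the $\Lambda_t$ are nested with cyclic quotients.

In $B_t(v)/B(v)$, the numerator retains the primes of the reversed edges with tail $v$, and the denominator those of the reversed edges with head $v$. Hence the pivots $\pi_t(v)$ of $\Lambda_t$ satisfy
\[
\big|\log\big(r^t\pi_t(v)\big)-\kappa_v-H_t(v)\big|\le(2m+1)\delta\le\eps .
\]
By parts (i) and (ii) of Lemma \ref{lem:flow}, if $C_1$ is large enough, then $0\le\log(r^t\pi_t(v))\ll W$ for all $v$ and $t$. Thus we have an $(r,\Gamma)$-chain with $\log\Gamma\ll W$. By part (iii),
\[
\log\big(r^{tk}\det\Lambda_t\big)=\sum_v\log\big(r^t\pi_t(v)\big)\ll\sum_{v\text{ regular}}\eps p(v)+\sum_{v\text{ irregular}}W\ll m^2W^2 .
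\]
Since $\eps\asymp k^{-1/3}(\log k)^{5/3}$ and $m^2W^2\asymp k^{2/3}(\log k)^{8/3}$, this proves Theorem \ref{thm:chain}. \qed

\subsection{Remarks on the exponent}
Up to logarithms, the construction uses $m$ orderings of a grid with $m^3$ points. Each step of the chain loses a factor $\exp(k/m)$, and the $m^2$ irregular vertices lose a factor of the same size. This is the origin of the exponent $2/3$. We do not claim that it is optimal. Theorem \ref{thm:main} settles the limit of $C_n^{1/n}$, but the true order of $\log(1/C_n)$ remains open.

\end{document}
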